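# Irreducible characters of the classical supergroups in odd characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a formula for the characters of all simple modules of the general linear and orthosymplectic supergroups, in every rank and every characteristic $p>2$, in terms of $p$-Kazhdan–Lusztig polynomials. For the periplectic and queer supergroups, the same formula reduces the character problem to the periplectic Brauer and Sergeev algebras. The main tool is a first fundamental theorem of invariant theory for all four families. Super Schur–Weyl duality fails in characteristic $p$, but we prove that it holds on the ideal generated by one explicit Young idempotent.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p>2$. Let $V=V_0\oplus V_1$ be a superspace with $\dim V_0=a\ge1$ and $\dim V_1=b\ge1$, and put $N=a+b$. Let $G$ be one of the following supergroups. The algebra $B_d$ acts on $V^{\otimes d}$ and commutes with $G$.

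| $G$ | structure preserved | $G_{\rm ev}$ | $B_d$ |
|---|---|---|---|
| $\mathbf{GL}(a\vert b)$ | none | $GL_a\times GL_b$ | $kS_d$ |
| $\mathbf{OSp}(a\vert b)$, $b$ even | even supersymmetric form | $O_a\times Sp_b$ | Brauer algebra, parameter $a-b$ |
| $\mathbf P(a)$, $a=b$ | odd supersymmetric form | $GL_a$ | periplectic Brauer algebra |
| $\mathbf Q(a)$, $a=b$ | odd involution $J$ | $GL_a$ | Sergeev superalgebra |

### Previous results

In characteristic zero the irreducible characters are known for all four families [Se, B, GS, PS, B+].

In characteristic $p$, the simple modules have been classified and Steinberg tensor product theorems are known; see [BKu, Ku, SW, BKl]. Marko and Zubkov determined the blocks of $\mathbf{GL}(a|b)$ and $\mathbf P(a)$ and proved a linkage principle for $\mathbf{OSp}$ [MZ1–MZ3]. Linkage restricts which composition factors can occur, but does not give their multiplicities.

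Characters have been computed in special cases, such as typical weights in type I (see [Sh]) and the Lie superalgebra $\mathfrak p(3)$ [R]. The weight multiplicities of polynomial simple $\mathbf{GL}(a|b)$-modules are Donkin's signed $p$-Kostka numbers [D2]. Giannelli and Lim [GL] reduced these to ordinary $p$-Kostka numbers and the multiplicities of projective summands in certain signed permutation modules. To my knowledge, no general character formula was known for any of the four families.

For reductive groups, Riche and Williamson [RW] expressed all tilting characters through $p$-Kazhdan–Lusztig polynomials. Sobaje [So], building on a theorem of Parshall and Scott, showed how to recover the simple characters from tilting characters.

The natural way to transfer this to supergroups is Schur–Weyl duality. However, Coulembier, Etingof, Kleshchev and Ostrik [CEKO] showed that $kS_d\to\operatorname{End}_{\mathbf{GL}(a|b)}(V^{\otimes d})$ need not be surjective.

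### What is new

**Main Theorem.** *Let $G=\mathbf{GL}(a|b)$ or $\mathbf{OSp}(a|b)$, and let $p$ be any odd prime. The characters of all simple $G$-modules are given in terms of antispherical $p$-Kazhdan–Lusztig polynomials by Theorems B and C below, the triangular recursion (7), and the tensor product decomposition of Lemma 6.*

As in [So], a character formula means a finite procedure using these polynomials and arithmetic with Laurent polynomials. In particular, we obtain such a formula for all signed $p$-Kostka numbers. For $\mathbf{GL}(a|b)$, every baby Verma multiplicity turns out to be a single decomposition number of a symmetric group (Corollary D).

Theorems A and B hold for all four families. For $\mathbf P(a)$ and $\mathbf Q(a)$ they reduce the character problem to the modular representation theory of $B_d$; I do not obtain a $p$-Kazhdan–Lusztig formula in these two cases. I also do not prove that ordinary Kazhdan–Lusztig polynomials suffice for large $p$.

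## 2. Precise statements

Modules are finite-dimensional supermodules. We identify representations of a supergroup with those of its Harish-Chandra pair [MS]. Homomorphisms are even unless stated otherwise. Composition multiplicities, and isomorphisms in the statements of theorems, are taken up to parity shift.

### 2.1. Schur–Weyl duality

Let $\kappa$ be the partition with
$$\kappa_i=b+(p-1)(a-i)\quad(1\le i\le a),\qquad \kappa'_j=a+(p-1)(b-j)\quad(1\le j\le b).$$
It is an $a\times b$ rectangle with two staircases attached. The box $(i,j)$ of the rectangle has hook length $p(a-i+b-j)+1$. The hook lengths in the staircases have the form $pu-v$ with $1\le v\le p-1$.

All hook lengths are thus prime to $p$, so the normalized Young symmetrizer $e_\kappa$ is an idempotent of $\mathbb Z_{(p)}S_{|\kappa|}$. We regard it as an element of $B_d$ for $d\ge|\kappa|$.

Let $\mathcal E_d$ be the superalgebra of all $G$-endomorphisms of $V^{\otimes d}$, even and odd.

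**Theorem A.** *For all four families and all $d\ge|\kappa|$, the image of $B_d\to\mathcal E_d$ contains the ideal $\mathcal E_de_\kappa\mathcal E_d$.*

Write $V_\varepsilon=\varepsilon V^{\otimes d}$. Call a primitive even idempotent $\varepsilon\in B_d$ **admissible** if $\varepsilon=e_\kappa\varepsilon e_\kappa$ and $V_\varepsilon\neq0$. Two idempotents are *equivalent* if their projective $B_d$-modules are isomorphic up to parity shift.

### 2.2. The Frobenius kernel

Let $\tilde G$ be the identity component $G^\circ$, replaced by its spin double cover when $G=\mathbf{OSp}(a|b)$ with $a\ge3$. Put $H=\tilde G_{\rm ev}$ and $\mathfrak g=\operatorname{Lie}G$.

Let $T$ be the standard maximal torus of $H$, with Lie algebra $\mathfrak t$ and weight lattice $\mathbb X\subset\frac12\mathbb Z^l$ in the usual coordinates $\epsilon_1,\dots,\epsilon_l$. For $\mathbf{GL}$ we list the coordinates of $GL_a$ first. For $\mathbf{OSp}$ we list the symplectic coordinates first. Set
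$$\|\mu\|=\max_i|\mu_i|,\qquad h(\mu)=\sum_i(l+1-i)\mu_i .$$

The sign of $h$ gives a decomposition $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n^+$, where $\mathfrak h=\mathfrak t$ except in type $\mathbf Q$. Let $\rho$ be the half-sum of the positive even roots, and $w_0$ the longest element of the Weyl group of $H$. Characters are Laurent polynomials in symbols $x^\mu$. Put
$$\mathsf D=\frac{\prod_{\alpha\text{ even positive}}(1-x^\alpha)}{\prod_{\beta\text{ odd negative}}(1+x^\beta)} .$$

Modules for the Frobenius kernel $G_1$ are modules for the restricted enveloping superalgebra $u(\mathfrak g)$. Let $\hat L(\lambda)$ be the simple $G_1T$-module of highest weight $\lambda\in\mathbb X$, and $\hat Q(\lambda)$ its projective cover. Let $Z(\mu)$ be the $G_1T$-module coinduced from the one-dimensional module $k_\mu$ of $\mathfrak t\oplus\mathfrak n^-$. Outside type $\mathbf Q$ this is the dual baby Verma module. Its character is
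$$\operatorname{ch}Z(\mu)=2^{\dim\mathfrak h_{\bar1}}x^\mu\operatorname{ch}\big(u(\mathfrak n^+)^*\big).$$

Put $\iota_\lambda=2$ if $\hat L(\lambda)$ has an odd automorphism, and $\iota_\lambda=1$ otherwise. The first case occurs exactly when $G=\mathbf Q(a)$ and an odd number of the $\lambda_i$ are prime to $p$ [BKl].

Call $\lambda$ **restricted** if $\hat L(\lambda)$ extends to $\tilde G$. Every coset of $p\mathbb X$ contains a restricted weight; they are described in §5. For an $H$-module $X$, the Frobenius twist $X^{[1]}$ is a $\tilde G$-module on which $\mathfrak g$ acts by zero.

### 2.3. The multiplicity formula

Fix a restricted weight $\lambda$, and define a weight $\omega$ as follows.

* For $\mathbf{GL}$, $\mathbf P$ and $\mathbf Q$, put $\omega=-l(\epsilon_1+\dots+\epsilon_l)$.
* For $\mathbf{OSp}$, put $\omega=\sum_{i>b/2}\epsilon_i$ if $\lambda\in\mathbb Z^l$, and $\omega=\frac12\sum_{i>b/2}\epsilon_i$ otherwise.

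Put $c=\|\lambda\|+16pN$ and choose $r$ with $p^{r+1}>2N^2c$. Set
$$\theta=p^r(\rho+\omega)-\rho,\qquad \gamma=p\theta+2(p-1)\rho,\qquad \Sigma=L_H(\theta)^*,$$
where $L_H(\theta)$ is the simple $H$-module of highest weight $\theta$. Let $\zeta$ be the lowest weight of $u(\mathfrak n^-)$.

We call $G=\mathbf{OSp}(a|b)$ with $a$ even the *even orthogonal case*. In that case let $\tau\in O_a$ be a reflection inducing $\epsilon_l\mapsto-\epsilon_l$.

**Theorem B.** *For all four families the following hold.*

1. *There are $d$ and an admissible $\varepsilon\in B_d$ such that $\lambda+\zeta-p\theta$ is a weight of $V_\varepsilon$ at which $h$ is minimal. For given $d$, such an $\varepsilon$ is unique up to equivalence.*
2. *For any such $\varepsilon$, we have $V_\varepsilon\cong\hat Q(\lambda)\otimes\Sigma^{[1]}$ over $G_1T$, except in the even orthogonal case, where $V_\varepsilon$ is the direct sum of this module and its $\tau$-twist.*
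3. *If $\|\mu\|>c$, then $[Z(\mu):\hat L(\lambda)]=0$. If $\|\mu\|\le c$, then*
$$\iota_\lambda\,[Z(\mu):\hat L(\lambda)]=\text{the coefficient of }x^{\mu-\gamma}\text{ in }\mathsf D\cdot\operatorname{ch}V_\varepsilon .$$

### 2.4. Evaluation by $p$-Kazhdan–Lusztig polynomials

For $G=\mathbf{GL}(a|b)$, let $\Gamma=GL_n$ with $n\ge d$. For $G=\mathbf{OSp}(a|b)$, let $\Gamma=Sp_{2n}$ with $n\ge d$ and $-2n\equiv a-b\pmod p$. Let $V'$ be the natural $\Gamma$-module, taken to be odd in the symplectic case.

By [DP], $B_d=\operatorname{End}_\Gamma(V'^{\otimes d})$. A primitive idempotent $\varepsilon$ is therefore labelled by the partition $\xi$ for which $\varepsilon V'^{\otimes d}$ is the indecomposable tilting module $T_\Gamma(\xi)$. Expand it in Weyl characters:
$$\operatorname{ch}T_\Gamma(\xi)=\sum_\eta n_{\eta\xi}\,\chi_\Gamma(\eta).$$

Riche and Williamson [RW] proved, for every $p$, that $n_{\eta\xi}={}^pn_{y,w}(1)$, the value of an antispherical $p$-Kazhdan–Lusztig polynomial. Here $\eta=y\bullet_p\nu$ and $\xi=w\bullet_p\nu$, with $\nu$ in the closed fundamental alcove, and $y,w$ are maximal in their cosets modulo the stabilizer of $\nu$. Weights in different orbits have $n_{\eta\xi}=0$.

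For $T$-modules $A,A'$ and a symmetric function $f$, define $f(A|A')$ by the substitution of power sums
$$p_j\mapsto\sum_{\mu\in\operatorname{wt}A}x^{j\mu}+(-1)^{j-1}\sum_{\mu\in\operatorname{wt}A'}x^{j\mu}.$$
Let $s_\eta$ be the Schur function and $sp_\eta$ the universal symplectic character [KT].

**Theorem C.** *If $\varepsilon$ has label $\xi$, then*
$$\operatorname{ch}V_\varepsilon=\begin{cases}\sum_\eta n_{\eta\xi}\,s_\eta(V_0|V_1)&\text{for }\mathbf{GL}(a|b),\\[2pt] \sum_\eta n_{\eta\xi}\,sp_\eta(V_1|V_0)&\text{for }\mathbf{OSp}(a|b).\end{cases}$$
*The partition $\xi$ labels an admissible idempotent exactly when this character is nonzero and $T_\Gamma(\xi)$ is a summand of the tilting module with character $s_\kappa s_1^{d-|\kappa|}$ (for $\mathbf{GL}$) or $s_{\kappa'}s_1^{d-|\kappa|}$ (for $\mathbf{OSp}$).*

**Corollary D.** *Let $G=\mathbf{GL}(a|b)$, and let $\xi$ label the idempotent of Theorem B. For $\|\mu\|\le c$, put $\nu=w_0(\mu-\gamma)$. Let $\eta$ be the partition with $\eta_i=\nu_i$ for $i\le a$, with $\eta'_j=\nu_{a+j}+a$ for $j\le b$, and with $\eta_{a+1}\le b$. Then*
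$$[Z(\mu):\hat L(\lambda)]=n_{\eta\xi}=[S^\eta:D^\xi].$$
*Here $S^\eta$ and $D^\xi$ are the Specht and simple modules of the symmetric group, and the last two numbers are read as zero if $|\eta|\ne|\xi|$.*

## 3. Recovering the parity operator from permutations

Let $\sigma_0$ act by $(-1)^i$ on $V_i$. Classical invariant theory generates the $G_{\rm ev}$-endomorphisms of tensor space from $B_d$ and $\sigma_0$. The operator $\sigma_0$ is not $G$-equivariant. We shall construct an equivariant replacement for it after tensoring with one fixed module.

Call a map between tensor products of copies of $V$ and $V^*$ **diagrammatic** if it is obtained by linear combinations, compositions and tensor products from:

* identities, symmetries, evaluation and coevaluation;
* the structure maps of $G$, namely the even or odd isomorphism $V\cong V^*$ and its inverse, or $J$.

Straightening strands and removing closed loops shows that the diagrammatic endomorphisms of $V^{\otimes d}$ form the image of $B_d$. Put
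$$K=e_\kappa V^{\otimes|\kappa|},\qquad Y=K\otimes K.$$
Maps involving $K$ are viewed as maps of tensor powers by means of $e_\kappa$. The module $K$ is a Steinberg supermodule of the kind studied by Zubkov [Z].

In this section we work with $\mathbf{GL}(V)$. Write its Lie superalgebra as $\mathfrak l=\mathfrak l_{-1}\oplus\mathfrak l_0\oplus\mathfrak l_1$, with $\mathfrak l_1=\operatorname{Hom}(V_1,V_0)$. Put $\operatorname{Ind}X=U(\mathfrak l)\otimes_{U(\mathfrak l_0)}X$. Grade tensor powers of $V$ by the number of factors from $V_0$.

We use the following results of Berele and Regev [BR]. In characteristic zero, a Young idempotent of shape $\eta$ cuts out a module with character $s_\eta(V_0|V_1)$. This character is zero exactly when $\eta_{a+1}>b$. If $\eta_a\ge b\ge\eta_{a+1}$, then
$$s_\eta(V_0|V_1)=\prod_{i,j}(x_i+y_j)\;s_{(\eta_1-b,\dots,\eta_a-b)}(x)\;s_{(\eta'_1-a,\dots,\eta'_b-a)}(y),\tag{1}$$
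where $\operatorname{ch}V_0=\sum x_i$ and $\operatorname{ch}V_1=\sum y_j$.

Since $e_\kappa$ is defined over $\mathbb Z_{(p)}$, formula (1) gives $\operatorname{ch}K$. The top and bottom degree pieces $K^+$ and $K^-$ have the characters of determinant twists of the Steinberg module of $GL_a\times GL_b$. They are therefore simple, and projective over $u(\mathfrak l_0)$. Moreover, $\dim K=2^{ab}\dim K^\pm$. Put $Y_0=K^+\otimes K^-$.

**Lemma 1.** *The natural map $\operatorname{Ind}Y_0\to Y$ is an isomorphism. The module $K$ is projective over $u(\mathfrak g)$.*

*Proof.* Let $E$ and $F$ be the products of all matrix units in $\mathfrak l_1$ and $\mathfrak l_{-1}$, respectively. For a highest weight vector $v$ of weight $\nu$, Kac's identity [Ka] reads
$$EFv=\pm\prod_{i\le a,\;j\le b}(\nu_i+\nu_{a+j}+a+1-i-j)\,v .$$
It holds over $\mathbb Z$, as one sees by performing the $ab$ odd reflections one at a time. For the highest weight vector of $K^+$, the factors are the hook lengths of $\kappa$ in the rectangle. Each is $1$ modulo $p$.

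Thus $F:K^+\to K^-$ and $E:K^-\to K^+$ are nonzero. They are $GL_a\times GL_b$-maps up to a character twist, so they are bijective.

The $\Lambda(\mathfrak l_{-1})$-linear map $\Lambda(\mathfrak l_{-1})\otimes K^+\to K$ is injective on the socle $F\otimes K^+$. It is therefore injective, and bijective by dimension. Likewise $\Lambda(\mathfrak l_1)\otimes K^-\cong K$.

Since $\mathfrak l_1$ kills $K^+$, we have $U(\mathfrak l_1)Y_0=K^+\otimes K$. Descending induction on the degree of the first factor gives $U(\mathfrak l_{-1})(K^+\otimes K)=Y$. So $\operatorname{Ind}Y_0\to Y$ is onto, and the dimensions agree.

It follows that $Y$ is projective over $u(\mathfrak l)$. So is $K$, being a summand of $K\otimes K^*\otimes K$. Finally, $u(\mathfrak l)$ is free over $u(\mathfrak g)$. ∎

**Lemma 2.** *There is an idempotent $u$ on $V\otimes K$, given by a linear combination of permutations, such that*
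$$V_0\otimes K^+\subset\operatorname{im}u,\qquad V_1\otimes K^-\subset\ker u,\qquad \operatorname{rank}u=a\dim K.$$

*Proof.* Number the factors of $V\otimes V^{\otimes|\kappa|}$ starting from $0$. In characteristic zero, the Jucys–Murphy element $\sum_{i\geq1}(0\,i)$ acts on the summand of $V\otimes K$ of shape $\kappa+\square$ by the content of the added box.

There is one addable box at the end of each of the first $a$ rows, with content congruent to $b-a+1$ modulo $p$. The other addable boxes lie at the bottom of the first $b$ columns, with content congruent to $b-a-1$. These residues differ because $p\ne2$. Hence the projection $u$ onto the summands of the first kind is a polynomial over $\mathbb Z_{(p)}$ in the Jucys–Murphy element.

By (1) and Pieri's rule, its image and kernel have characters $\operatorname{ch}V_0\cdot\operatorname{ch}K$ and $\operatorname{ch}V_1\cdot\operatorname{ch}K$. This gives the rank. The inclusions follow by looking at the top and bottom degrees. ∎

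By Lemma 1 and the tensor identity, $V^{\otimes j}\otimes Y=\operatorname{Ind}(V^{\otimes j}\otimes Y_0)$. Let $\tilde\sigma$ be the unique $\mathbf{GL}(V)$-endomorphism of $V\otimes Y$ that equals $\sigma_0\otimes1$ on $V\otimes Y_0$. View it as an element of $\operatorname{End}V\otimes\operatorname{End}Y$, and let $R\subset\operatorname{End}Y$ be the unital superalgebra generated by its matrix entries.

**Proposition 3.** *The operator $\tilde\sigma$ is a linear combination of permutations. The algebra $R$ is supercommutative, $R=k\oplus\mathfrak m$ with $\mathfrak m$ a nilpotent ideal, and $\tilde\sigma\equiv\sigma_0\pmod{\mathfrak m}$.*

*Proof.* On $V\otimes K\otimes K$, let $u'$ be $u$ acting on $V$ and the first copy of $K$. Let $u''$ be $u$ acting on $V$ and the second copy. Lemma 2 and a dimension count give
$$\operatorname{Ind}(V_0\otimes Y_0)=\operatorname{im}u',\qquad\operatorname{Ind}(V_1\otimes Y_0)=\ker u''.$$
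Thus $\operatorname{im}u'$ and $\ker u''$ are complementary. Exchanging the copies of $K$ shows that $\operatorname{im}u''$ and $\ker u'$ are also complementary.

Put $z=u'+1-u''$. If $zv=0$, then
$$u'v=-(1-u'')v\in\operatorname{im}u'\cap\ker u''=0,$$
and so $v\in\ker u'\cap\operatorname{im}u''=0$. Hence $z$ is invertible, and $z^{-1}$ is a polynomial in $z$. The projection onto $\operatorname{im}u'$ along $\ker u''$ is $u'z^{-1}$. Therefore
$$\tilde\sigma=2u'z^{-1}-1,$$
which proves the first assertion.

The two copies of $\tilde\sigma$ on $V\otimes V\otimes Y$ commute, because they commute on the generating subspace $V\otimes V\otimes Y_0$. This says exactly that the entries of $\tilde\sigma$ supercommute.

Let $Y_j$ be the span of the images of $Y_0$ under products of at most $j$ odd elements of $\mathfrak l$, and put $Y_{-1}=0$. If $y$ is a product of $j$ odd elements, $v\in V$ is homogeneous and $w\in Y_0$, then
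$$y(v\otimes w)\equiv\pm\, v\otimes yw\pmod{V\otimes Y_{j-1}}.$$
Induction on $j$ shows that $\tilde\sigma-\sigma_0\otimes1$ maps $V\otimes Y_j$ into $V\otimes Y_{j-1}$. Its entries therefore generate a nilpotent ideal $\mathfrak m$ with $R=k\oplus\mathfrak m$. ∎

## 4. Proof of Theorem A

We return to an arbitrary $G$ from the table.

**Proposition 4.** *There is $g\in G^\circ(R)$ such that $\sigma=g\sigma_0g^{-1}$ is a diagrammatic endomorphism of $V\otimes Y$.*

*Proof.* On $\operatorname{End}V\otimes R$, let $\dagger$ be the identity in type $\mathbf{GL}$, the adjoint for the form in types $\mathbf{OSp}$ and $\mathbf P$, and conjugation by $J$ in type $\mathbf Q$. It is an involutive automorphism or anti-automorphism of the even part. It preserves diagrammatic maps, since it only bends the strand $V$ or composes it with $J$.

We have $\sigma_0^\dagger=\pm\sigma_0$. With the same sign, put $v=\frac12(\tilde\sigma\pm\tilde\sigma^\dagger)$. Then $v^\dagger=\pm v$ and $v\equiv\sigma_0\pmod{\mathfrak m}$.

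Choose a power $q$ of $p$ with $\mathfrak m^q=0$. Every even matrix congruent to $1$ has $q$-th power $1$. Hence $\sigma=v^q$ is diagrammatic and satisfies
$$\sigma^2=1,\qquad\sigma^\dagger=\pm\sigma,\qquad\sigma\equiv\sigma_0\pmod{\mathfrak m}.$$

Put $w=\sigma\sigma_0$. Then $w^\dagger=w^{-1}$ in types $\mathbf{OSp}$ and $\mathbf P$, and $w^\dagger=w$ in the other types. Also $w\equiv1$. Thus $w\in G^\circ(R)$ and $w^q=1$.

Take $g=w^{(q+1)/2}$. Then $g^2=w$, and $\sigma_0w\sigma_0=w^{-1}$ gives $g\sigma_0g^{-1}=g^2\sigma_0=\sigma$. ∎

For a $G^\circ$-module $M$, the point $g$ gives an element of $\operatorname{End}M\otimes R$, and hence an operator on $M\otimes Y$. For a linear map $\phi:M\to M'$ between $G^\circ$-modules, put
$$\hat\phi=g(\phi\otimes1_Y)g^{-1}:M\otimes Y\to M'\otimes Y .$$
This operation is linear and respects composition. If $\phi$ is $G^\circ$-equivariant, then $\hat\phi=\phi\otimes1_Y$.

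*Proof of Theorem A.* Use the first fundamental theorems for $GL_n$, $O_n$ and $Sp_{2n}$ in characteristic different from $2$ [DP]. They say that the $G_{\rm ev}$-maps between the summands $V_{i_1}\otimes\dots\otimes V_{i_d}$ of $V^{\otimes d}$ are spanned by complete contractions. Up to sign, each contraction is an element of $B_d$ composed on both sides with projections onto such summands. Hence the algebra of all $G_{\rm ev}$-endomorphisms of $V^{\otimes d}$ is generated by the image of $B_d$ and $\sigma_0\otimes1^{\otimes(d-1)}$.

Write $f\in\mathcal E_d$ as a noncommutative polynomial in these generators, and apply $\phi\mapsto\hat\phi$. The last generator becomes $\sigma$, acting on the first factor and on $Y$. Therefore $\hat f=f\otimes e_\kappa\otimes e_\kappa$ is diagrammatic.

Compose this map with the symmetry exchanging the first $|\kappa|$ and the last $|\kappa|$ factors, and take the partial supertrace over the last $|\kappa|$ factors. The result is $fe_\kappa\otimes e_\kappa$ or $e_\kappa f\otimes e_\kappa$, according to the side on which we composed. Repeating the operation shows that $fe_\kappa$ and $e_\kappa f$ are diagrammatic. So is $fe_\kappa f'=(fe_\kappa)(e_\kappa f')$ for all $f,f'\in\mathcal E_d$. ∎

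**Corollary 5.**

1. *If $\varepsilon$ is admissible, then $V_\varepsilon$ is indecomposable over $G$. For fixed $d$, it determines $\varepsilon$ up to equivalence among admissible idempotents.*
2. *Let $M,M'$ be $G^\circ$-modules such that $M$ is a summand of $M'$ over $G^\circ_{\rm ev}$. Then $M\otimes Y$ is a summand of $M'\otimes Y$ over $G^\circ$.*

*Proof.* (1) For admissible $\varepsilon,\varepsilon'$, Theorem A shows that every even or odd $G$-map $V_\varepsilon\to V_{\varepsilon'}$ comes from $\varepsilon'B_d\varepsilon$. So the even endomorphism ring of $V_\varepsilon$ is a nonzero quotient of a local ring. An isomorphism and its inverse lift to elements whose products are units in the corresponding local rings. This gives an equivalence of idempotents.

(2) It suffices to show that $\hat\phi$ is $G^\circ$-equivariant whenever $\phi$ is $G^\circ_{\rm ev}$-equivariant.

Let $y\in G^\circ(A)$ for a supercommutative algebra $A$. Since $\tilde\sigma$ is invariant, conjugation by $y$ on $\operatorname{End}Y\otimes A$ induces an automorphism $y_R$ of $R\otimes A$. Invariance of $\sigma$ means $y\,y_R(\sigma)\,y^{-1}=\sigma$. Hence $g'=y\,y_R(g)$ also conjugates $\sigma_0$ to $\sigma$.

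Thus $g^{-1}g'$ centralizes $\sigma_0$. It therefore lies in $G^\circ_{\rm ev}(R\otimes A)$ and commutes with $\phi$. The transform of $\hat\phi$ by $y$ is $g'\phi g'^{-1}=g\phi g^{-1}=\hat\phi$. ∎

## 5. Two facts about the Frobenius kernel

Versions of these facts are standard; compare [J, BKl, Ku, SW]. We give proofs that cover all our groups at once.

**Lemma 6.** *Every simple $G_1$-module extends to $\tilde G$. A $\tilde G$-module that is semisimple over $G_1$ has the form $\bigoplus_iL_i\otimes X_i^{[1]}$, where the $L_i$ are $\tilde G$-modules that are simple and pairwise nonisomorphic over $G_1$. The simple $\tilde G$-modules are the modules $\hat L(\lambda)\otimes L_H(\nu)^{[1]}$ with $\lambda$ restricted.*

*Proof.* Let $L$ be a simple $G_1$-module, that is, a simple module for $u(\mathfrak g)\rtimes\mathbb Z/2$. The connected group $H$ fixes each maximal ideal of this algebra. It therefore acts on the quotient $\operatorname{End}_kL$, fixing the parity operator.

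The resulting projective representation lifts to a representation $\varphi$ of $H$, because $H$ is a product of general linear groups and simply connected semisimple groups. For $y\in\mathfrak g_{\bar0}$, the operator $y-d\varphi(y)$ is a scalar. These scalars form a restricted character of $\mathfrak g_{\bar0}$, which is the differential of a character of $H$. Twisting $\varphi$ by that character makes $L$ a $(\mathfrak g,H)$-module.

The remaining assertions follow from the isotypic decomposition, with $X_i^{[1]}=\operatorname{Hom}_{G_1}(L_i,-)$. ∎

The restricted weights are explicit. For $\mathbf Q(a)$ they are the restricted $p$-strict weights of [BKl]. In the other types they are given by
$$0\le\langle\lambda^\alpha,\alpha^\vee\rangle<p\qquad\text{for all simple roots }\alpha\text{ of }H .$$
Here $\lambda^\alpha=\lambda$, except for $\alpha=2\epsilon_{b/2}$ in type $\mathbf{OSp}$. For that root, $\lambda^\alpha$ is obtained by odd reflections [BKu, SW]: for $j=b/2+1,\dots,l$ in turn, replace $\lambda$ by $\lambda-\epsilon_{b/2}+\epsilon_j$ unless $\lambda_{b/2}+\lambda_j=0$ in $k$.

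Indeed, $\lambda^\alpha$ is the highest weight of $\hat L(\lambda)$ for a positive system in which $\alpha$ or $\alpha/2$ is simple. If $\lambda$ is restricted, then $s_\alpha\lambda^\alpha$ is also a weight, and the PBW theorem forces the inequalities. Conversely, two solutions in one coset of $p\mathbb X$ differ by $p$ times a character of $H$. Lemma 6 thus shows that every solution is restricted.

**Lemma 7.** *We have $\operatorname{ch}\hat Q(\lambda)=q_\lambda\operatorname{ch}u(\mathfrak n^-)$, where*
$$q_\lambda=\iota_\lambda\sum_\mu[Z(\mu):\hat L(\lambda)]\,x^\mu .$$
*In particular, $\lambda+\zeta$ is the unique $h$-minimal weight of $\hat Q(\lambda)$.*

*Proof.* The module $\hat Q(\lambda)$ is free over the local algebra $u(\mathfrak n^-)$. By Frobenius reciprocity, the space of all even and odd maps $\hat Q(\lambda)\to Z(\mu)$ is dual to $(\hat Q(\lambda)/\mathfrak n^-\hat Q(\lambda))_\mu$. Its dimension is $\iota_\lambda[Z(\mu):\hat L(\lambda)]$. This number is positive for $\mu=\lambda$. For $\mu\neq\lambda$ it vanishes unless $h(\mu)>h(\lambda)$. ∎

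## 6. Proof of Theorem B

Steps 1 and 2 adapt the truncated-category argument of [So, §3], credited there to Pillen. Step 3 uses Corollary 5 to find the resulting module inside tensor space.

Let $L$ be the $\tilde G$-module extending $\hat L(\lambda)$. Let $\mathrm{St}_j$ be the $j$-th Steinberg module of $H$. Put
$$I=U(\mathfrak g)\otimes_{U(\mathfrak g_{\bar0})}(\mathrm{St}_1^*\otimes\mathrm{St}_1),\qquad M=Y^*\otimes L\otimes I,\qquad P=M\otimes Y .$$
The module $P$ maps onto $L$. It is projective over $G_1$, and hence also injective over $G_1$.

We first bound its weights. For each $i$, the sum of $|\alpha_i|$ over the weights $\alpha$ of $\mathfrak g\subset V\otimes V^*$, counted with multiplicity, is at most $4N$. Also $\|\rho\|\le N$, and the weights of $K$ have norm at most $2pN$.

Hence the weights of $Y$, $Y^*$ and $I$ have norm at most $4pN$, and those of $L$ have norm at most $\|\lambda\|+4pN$. Put $C=N^2c$. Every weight $\mu$ of $P$ satisfies
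$$\|\mu\|\le c,\qquad|h(\mu)|\le C,\qquad\text{where }2C<p^{r+1}.\tag{2}$$

### Step 1. A vanishing statement for $H$

The Weyl module of highest weight $\omega$ is simple. It is a character, a minuscule module, or the module $\Lambda^{\lfloor a/2\rfloor}V_0$ or one of its two halves; the last are simple for odd $p$ [J, II.8.21]. Consequently $L_H(\theta)=\mathrm{St}_r\otimes L_H(\omega)^{[r]}$ is a simple Weyl module [J, II.3.19].

The functor $X\mapsto\mathrm{St}_r\otimes X^{[r]}$ is an equivalence onto a direct summand of the category of $H$-modules [J, II.10.5]. So a simple module having a nonsplit extension with $\Sigma$, in either direction, has the form $L_H(p^r(\rho+\nu)-\rho)^*$ with $\nu>\omega$. Such a module has a weight with $h\le-h(\theta)-p^r$. Therefore
$$\operatorname{Ext}^1_H(\Sigma,X)=\operatorname{Ext}^1_H(X,\Sigma)=0\quad\text{if all weights of }X\text{ have }h>-h(\theta)-p^r.\tag{3}$$

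### Step 2. A $\tilde G$-structure on $\hat Q(\lambda)\otimes\Sigma^{[1]}$

Let $\mathcal B$ be the category of $\tilde G$-modules all of whose weights have $h\ge-p\,h(\theta)-C$. It is closed under subquotients and contains $P\otimes\Sigma^{[1]}$. For $M'\in\mathcal B$ we have
$$\operatorname{Hom}_{\tilde G}(P\otimes\Sigma^{[1]},M')=\operatorname{Hom}_H\big(\Sigma,\operatorname{Hom}_{G_1}(P,M')^{[-1]}\big),$$
$$\operatorname{Hom}_{\tilde G}(M',P\otimes\Sigma^{[1]})=\operatorname{Hom}_H\big((\operatorname{Hom}_{G_1}(M',P)^{[-1]})^*,\Sigma\big).$$
The two untwisted modules on the right depend exactly on $M'$. By (2), they satisfy the hypothesis of (3). Thus $P\otimes\Sigma^{[1]}$ is both projective and injective in $\mathcal B$.

Choose an indecomposable summand $Q$ of it that maps onto the simple module $L\otimes\Sigma^{[1]}$. Then $Q$ is projective and injective in $\mathcal B$, and it has simple head.

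By Lemma 6, the $G_1$-head of $Q$ is $L\otimes X^{[1]}$, where $X$ has simple head $\Sigma$. By (2), the submodules of $X$ satisfy the hypothesis of (3), so $X=\Sigma$. Since $Q$ is projective over $G_1$, we conclude that
$$Q\cong\hat Q(\lambda)\otimes\Sigma^{[1]}\quad\text{over }G_1T.\tag{4}$$
By Lemma 7, the unique $h$-minimal weight of $Q$ is $\lambda+\zeta-p\theta$.

### Step 3. The module $Q$ occurs in tensor space

The choice of $\omega$ makes all weights of $M\otimes\Sigma^{[1]}$ integral, so it is a $G^\circ$-module. The PBW filtration of $I$ gives it an $H$-filtration with sections $X\otimes\Sigma'$. Here the weights of $X$ have norm at most $c$, and $\Sigma'=\mathrm{St}_1\otimes\Sigma^{[1]}$ is the simple Weyl module of highest weight
$$\theta'=(p^{r+1}-1)\rho-p^{r+1}w_0\omega .$$

By (2), $\theta'+\mu$ is strictly dominant for every weight $\mu$ of $X$. In types $\mathbf{GL}$, $\mathbf P$ and $\mathbf Q$ its coordinates are also positive, since those of $\theta'$ are at least $p^{r+1}$.

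The tensor identity and Kempf vanishing give $X\otimes\Sigma'$ a filtration by the induced modules of highest weights $\theta'+\mu$. The same argument gives its dual a good filtration. Thus $M\otimes\Sigma^{[1]}$ is tilting over $H$, and its indecomposable summands $T_H(\nu)$ have highest weights of the form $\nu=\theta'+\mu$.

Each such $T_H(\nu)$ is, up to parity, an $H$-summand of a tensor power of $V$. We check this one factor of $H$ at a time.

* For a general linear factor, $\nu$ is a partition with distinct parts. It is therefore $p$-regular, and its tilting module is a summand of a tensor power of the natural module ([D1]; see also §7).
* For a symplectic or orthogonal factor, restrict the corresponding tilting module of $GL(V_i)$. The restriction is tilting, being a summand of a tensor power of the natural module. It has $\nu$ as its unique $h$-maximal weight, so it contains the required summand. A negative last coordinate in the even orthogonal case is handled by conjugating with $\tau$.

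Corollary 5(2) now shows that $P\otimes\Sigma^{[1]}$ is a $G^\circ$-summand of a direct sum of modules $V^{\otimes j}\otimes Y$ and their parity shifts. By Krull–Schmidt, $Q$ is, up to parity, a $G^\circ$-summand of some $e_\kappa V^{\otimes d}$. Decomposing $e_\kappa$ into primitive idempotents, we find an admissible $\varepsilon$ such that $Q$ is a $G^\circ$-summand of $V_\varepsilon$.

### Step 4. Identifying $V_\varepsilon$

Suppose that $\varepsilon$ is any admissible idempotent such that $Q$ is a $G^\circ$-summand of $V_\varepsilon$. By Corollary 5(1), $V_\varepsilon$ is indecomposable over $G$.

If $G$ is connected, then $V_\varepsilon=Q$. The same holds for $\mathbf{OSp}(a|b)$ with $a$ odd, since then $G=G^\circ\times\{\pm1\}$ and $-1$ acts by $(-1)^d$.

In the even orthogonal case, $\tau\theta$ is dominant and $h(\theta)-h(\tau\theta)\ge p^r$. Hence every weight of $Q^\tau$ has
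$$h\ge-p\,h(\theta)+p^{r+1}-C>-p\,h(\theta)+C\ge h(\lambda+\zeta-p\theta).$$
In particular $Q^\tau\not\cong Q$, so $\operatorname{ind}_{G^\circ}^GQ$ is indecomposable. It is a summand of
$$\operatorname{ind}_{G^\circ}^GV_\varepsilon=V_\varepsilon\oplus(V_\varepsilon\otimes\mathrm{sgn}),$$
and it is unchanged by the sign twist. Thus $V_\varepsilon\cong\operatorname{ind}_{G^\circ}^GQ$, which restricts to $Q\oplus Q^\tau$.

In every case, the $G$-module $V_\varepsilon$ is determined by $Q$ and $d$, and its $h$-minimal weight is $\lambda+\zeta-p\theta$. With Step 3, this proves the existence assertion in (1).

### Step 5. Uniqueness

Conversely, let $\varepsilon$ be admissible, and suppose that $\lambda+\zeta-p\theta$ is an $h$-minimal weight of $V_\varepsilon$. Then $V_\varepsilon\in\mathcal B$. By Lemma 1, $V_\varepsilon$ is projective over $G_1T$. By Lemma 7, its summands $\hat Q(\mu)$ all satisfy $h(\mu)\ge h(\lambda-p\theta)$, and one of them has $\mu=\lambda-p\theta$.

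After a parity shift if necessary, the $L$-isotypic part of the $G_1$-head of $V_\varepsilon$ is therefore $L\otimes X^{[1]}$, where $-\theta$ is an $h$-minimal weight of $X$. So $\Sigma$ is a composition factor of $X$. By (3), it embeds in $X$.

Projectivity of $Q$ in $\mathcal B$ lifts the composite
$$Q\to L\otimes\Sigma^{[1]}\hookrightarrow L\otimes X^{[1]}$$
to a map $Q\to V_\varepsilon$. This is a map between projective $G_1$-modules that is injective on heads, so it is injective. It splits because $Q$ is injective in $\mathcal B$.

Step 4 now applies to $\varepsilon$. Together with (4) and Corollary 5(1), it proves assertions (1) and (2).

### Step 6. Extracting the multiplicities

Since $\hat Q(\lambda)$ is a $G_1T$-summand of $P$, the polynomial $q_\lambda$ is supported on $\|\mu\|\le c$. The PBW theorem gives
$$\mathsf D\cdot\operatorname{ch}u(\mathfrak n^-)=x^{-2(p-1)\rho}\prod_{\alpha\text{ even positive}}(1-x^{p\alpha}).$$
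Put $\varpi=\rho+\omega$. Equation (4), Lemma 7 and Weyl's formula for $\Sigma$ give
$$\mathsf D\cdot\operatorname{ch}Q=q_\lambda\,x^{-\gamma}\sum_w\operatorname{sgn}(w)\,x^{p^{r+1}(\varpi-w\varpi)},\tag{5}$$
where $w$ runs over the Weyl group of $H$.

For $w\ne1$ we have $h(\varpi-w\varpi)\ge1$. Since $p^{r+1}>2C$, only $w=1$ contributes to the coefficient of $x^{\mu-\gamma}$ when $\|\mu\|\le c$.

In the even orthogonal case, $\tau$ fixes $\mathsf D$ and $\rho$, so
$$\mathsf D\cdot\operatorname{ch}Q^\tau=\tau(q_\lambda)\,x^{-\gamma}\sum_w\operatorname{sgn}(w)\,x^{p^{r+1}(\varpi-\tau w\varpi)}.\tag{6}$$
Here $h(\varpi-\tau w\varpi)\ge h(\varpi-\tau\varpi)\ge1$ for every $w$. Thus (6) contributes nothing to those coefficients. This proves assertion (3). ∎

## 7. Proofs of Theorem C, Corollary D and the Main Theorem

Let $\mathcal O$ be the ring of Witt vectors of $k$.

*Proof of Theorem C.* **Type $\mathbf{GL}$.** Let $D^\xi$ be the simple $kS_d$-module attached to $\varepsilon$, and lift $\varepsilon$ to an idempotent of $\mathcal OS_d$. By Brauer reciprocity, over the fraction field the lift is a sum of primitive idempotents, of which $[S^\eta:D^\xi]$ have shape $\eta$.

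Evaluating on $V'$ gives the character $\sum_\eta[S^\eta:D^\xi]s_\eta$, whose highest weight is $\xi$. So the two labellings agree, every $p$-regular partition occurs as a label, and $n_{\eta\xi}=[S^\eta:D^\xi]$. Evaluating on $V$ gives the stated formula.

**Type $\mathbf{OSp}$.** The superdimensions of $V$ and $V'$ agree only modulo $p$. We therefore deform the parameter, in the manner of Comes and Ostrik [CO]. Lift $\varepsilon$ to an idempotent $\tilde\varepsilon$ of the Brauer algebra over $\mathcal O[[t]]$ with parameter $a-b+t$.

Let $W$ be a split orthosymplectic superspace over $\mathcal O$, and let $y$ be a point of its torus. Put $y'=-\sigma_0y$. For a Brauer diagram $\Delta$,
$$\operatorname{tr}(y\Delta\mid W^{\otimes d})=(-1)^d\operatorname{str}(y'\Delta\mid W^{\otimes d}).$$
The supertrace is a product over the loops obtained by closing $\Delta$. A loop with winding number $0$ contributes $\operatorname{sdim}W$. A loop with winding number $\pm j\neq0$ contributes $\operatorname{str}(y'^j)=-p_j(W_1|W_0)$.

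Hence there is a symmetric function
$$f=\sum_{|\eta|\le d}f_\eta(t)\,sp_\eta,\qquad f_\eta\in\mathcal O[[t]],$$
with the following property. Whenever $\operatorname{sdim}W\equiv a-b\pmod p$, the character of $\varepsilon W_k^{\otimes d}$ is $f(W_1|W_0)$ evaluated at $t=\operatorname{sdim}W-(a-b)$.

Take $W$ purely odd of rank $2n$, for the infinitely many $n\ge d$ with $-2n\equiv a-b\pmod p$. Then $f_\eta(-2n-a+b)$ is the multiplicity of a Weyl character in a summand of $V'^{\otimes d}$. It is an integer between $0$ and the coefficient of $sp_\eta$ in $s_1^d$. So $f_\eta$ takes some value infinitely often on $p\mathcal O$.

By Weierstrass preparation, $f_\eta$ is constant. It therefore equals $n_{\eta\xi}$. Taking $W$ to be the standard lift of $V$ proves the formula.

**Admissibility.** The idempotent $\varepsilon$ is equivalent to a summand of $e_\kappa$ exactly when $T_\Gamma(\xi)$ is a summand of $e_\kappa V'^{\otimes d}$. This tilting module has the stated character. The partition $\kappa$ is transposed in the symplectic case because $V'$ is odd. ∎

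*Proof of Corollary D.* Every weight of $V_\varepsilon=Q$ has all coordinates at least $p^{r+1}-c>N$. So every nonzero term $n_{\eta\xi}s_\eta(V_0|V_1)$ in Theorem C has $\eta_a\ge b\ge\eta_{a+1}$.

Let $\nu=(\eta_1,\dots,\eta_a,\eta'_1-a,\dots,\eta'_b-a)$. By (1) and Weyl's formula,
$$\mathsf D\cdot s_\eta(V_0|V_1)=\sum_w\operatorname{sgn}(w)\,x^{\rho+w(w_0\nu-\rho)}.$$
The only antidominant exponent here is $w_0\nu$.

For $\|\mu\|\le c$, the weight $\mu-\gamma$ is antidominant and its coordinates exceed $N$. Exactly one partition $\eta$ can therefore contribute to the coefficient in Theorem B(3), namely the one in the statement. ∎

*Proof of the Main Theorem.* Choose one restricted weight $\lambda$ in each of the finitely many cosets of $p\mathbb X$.

For each $d$, Theorem C lists the admissible labels and their characters in terms of $p$-Kazhdan–Lusztig polynomials. Increase $d$ until the minimal weight specified in Theorem B(1) appears; that theorem guarantees that it does. Theorem B(3) then gives every $[Z(\mu):\hat L(\lambda)]$. Translation by $p\mathbb X$ gives these multiplicities for all $\lambda\in\mathbb X$.

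The identity
$$[Z(\mu):\hat L(\mu)]\dim\hat L(\mu)_\nu=\dim Z(\mu)_\nu-\sum_{h(\lambda)<h(\mu)}[Z(\mu):\hat L(\lambda)]\dim\hat L(\lambda)_\nu\tag{7}$$
determines all weight multiplicities of all $\hat L(\mu)$, by induction on $h(\mu-\nu)$.

By Lemma 6, every simple $\tilde G$-module is $\hat L(\lambda)\otimes L_H(\nu)^{[1]}$ with $\lambda$ restricted. The character of $L_H(\nu)$ is given by $p$-Kazhdan–Lusztig polynomials [RW, So]. The simple $G^\circ$-modules are those with integral weights.

Finally, a simple $G$-module restricts to a simple $G^\circ$-module, except that in the even orthogonal case it restricts to $L\oplus L^\tau$ when $\operatorname{ch}L$ is not $\tau$-invariant. ∎

For $\mathbf P(a)$ and $\mathbf Q(a)$, the same argument computes all simple characters from the characters of the admissible $V_\varepsilon$ and the simple characters of $GL_a$. Lifting $\varepsilon$ to $\mathcal O$ expresses $\operatorname{ch}V_\varepsilon$ through characteristic-zero characters and the $p$-modular decomposition numbers of $B_d$. Determining those decomposition numbers is the problem left open here.

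## References

[B+] M. Balagović et al., *Translation functors and decomposition numbers for the periplectic Lie superalgebra $\mathfrak p(n)$*, Math. Res. Lett. 26 (2019).

[BR] A. Berele, A. Regev, *Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras*, Adv. Math. 64 (1987).

[B] J. Brundan, *Kazhdan–Lusztig polynomials and character formulae for the Lie superalgebra $\mathfrak{gl}(m|n)$*, J. Amer. Math. Soc. 16 (2003).

[BKl] J. Brundan, A. Kleshchev, *Modular representations of the supergroup $Q(n)$, I*, J. Algebra 260 (2003).

[BKu] J. Brundan, J. Kujawa, *A new proof of the Mullineux conjecture*, J. Algebraic Combin. 18 (2003).

[CO] J. Comes, V. Ostrik, *On blocks of Deligne's category $\underline{\mathrm{Rep}}(S_t)$*, Adv. Math. 226 (2011).

[CEKO] K. Coulembier, P. Etingof, A. Kleshchev, V. Ostrik, *Super invariant theory in positive characteristic*, arXiv:2211.11933.

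[DP] C. De Concini, C. Procesi, *A characteristic free approach to invariant theory*, Adv. Math. 21 (1976).

[D1] S. Donkin, *On tilting modules for algebraic groups*, Math. Z. 212 (1993).

[D2] S. Donkin, *Symmetric and exterior powers, linear source modules and representations of Schur superalgebras*, Proc. London Math. Soc. 83 (2001).

[GL] E. Giannelli, K. J. Lim, *On signed $p$-Kostka matrices*, arXiv:2003.10900.

[GS] C. Gruson, V. Serganova, *Cohomology of generalized supergrassmannians and character formulae for basic classical Lie superalgebras*, Proc. London Math. Soc. 101 (2010).

[J] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., AMS, 2003.

[Ka] V. Kac, *Representations of classical Lie superalgebras*, Lecture Notes in Math. 676 (1978).

[KT] K. Koike, I. Terada, *Young-diagrammatic methods for the representation theory of the classical groups of type $B_n$, $C_n$, $D_n$*, J. Algebra 107 (1987).

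[Ku] J. Kujawa, *The Steinberg tensor product theorem for $GL(m|n)$*, Contemp. Math. 413 (2006).

[MZ1] F. Marko, A. N. Zubkov, *Blocks for general linear supergroup $GL(m|n)$*, arXiv:1507.05027.

[MZ2] F. Marko, A. N. Zubkov, *Linkage principle for ortho-symplectic supergroups*, arXiv:1608.01545.

[MZ3] F. Marko, A. N. Zubkov, *Linkage for periplectic supergroups in positive characteristic*, arXiv:2311.02136.

[MS] A. Masuoka, T. Shibata, *Algebraic supergroups and Harish-Chandra pairs over a commutative ring*, Trans. Amer. Math. Soc. 369 (2017).

[PS] I. Penkov, V. Serganova, *Characters of finite-dimensional irreducible $\mathfrak q(n)$-modules*, Lett. Math. Phys. 40 (1997).

[R] Y. Ren, *The representations of the Lie superalgebra $\mathfrak p(3)$ in prime characteristic*, arXiv:2601.15932; appendix, arXiv:2606.27707.

[RW] S. Riche, G. Williamson, *Smith–Treumann theory and the linkage principle*, arXiv:2003.08522.

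[Se] V. Serganova, *Kazhdan–Lusztig polynomials and character formula for the Lie superalgebra $\mathfrak{gl}(m|n)$*, Selecta Math. 2 (1996).

[Sh] T. Shibata, *Typical representations of admissible type I algebraic supergroups*, arXiv:2610.23055.

[SW] B. Shu, W. Wang, *Modular representations of the ortho-symplectic supergroups*, Proc. London Math. Soc. 96 (2008).

[So] P. Sobaje, *On character formulas for simple and tilting modules*, arXiv:1902.10308.

[Z] A. N. Zubkov, *$GL(m|n)$-supermodules with good and Weyl filtrations*, arXiv:1406.3757.
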